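# Conformal invariance of critical planar spin systems without integrability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Critical planar lattice models are expected to be conformally invariant whether or not they are solvable, but the known proofs start from an exactly solvable structure. We consider an arbitrary isotropic nearest-neighbour spin system on the square lattice and assume a mixing bound of Russo–Seymour–Welsh type. We prove that every subsequential scaling limit of a relevant scalar observable is a finite sum of conformal primary fields, which satisfy the Virasoro Ward identities. For the Blume–Capel model we deduce, with no further assumption, that all scaling limits of the spin correlations are conformally covariant at every point of continuous phase transition, tricritical points included.

## 1. Introduction

### 1.1. Conformal invariance and integrability

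**1.1.1. Historical background.** Polyakov [Po] predicted that critical correlations are Möbius covariant. Belavin, Polyakov and Zamolodchikov [BPZ] added that in the plane there is a holomorphic stress tensor, which generates all local conformal transformations. Neither prediction refers to an exact solution.

The proofs have gone model by model. Chelkak and Smirnov [CS] used discrete holomorphic fermions to treat the Ising model on isoradial graphs, and the square-lattice spin correlations followed in [CHI]. Recent work covers the six-vertex model [DKLM, ADHLM1] and the four-state Potts model [ADHLM2]. The random-cluster models with $1\le q\le4$ are announced in [OA1]. Small non-integrable perturbations of the Ising model are treated in [GGM] and [OA2]. In each case the model has a special algebraic structure or is close to one that does.

Physics offers a general explanation, due to Zamolodchikov [Z] and Polchinski [Pc]: reflection positivity forces the trace of the stress tensor to vanish at large distances. That argument assumes a Euclidean invariant field theory with a conserved stress tensor. A lattice model comes with neither.

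**1.1.2. Our results.** We carry out this explanation on the lattice. The main new ingredient is a Noether theorem. Mixing alone produces a lattice stress tensor, conserved up to rapidly decaying errors. We build it from dislocations whose cores are hidden inside frozen segments, and then cancel the effect of the segments. A second ingredient bounds the influence of an observable on all its surroundings by its influence on one half-plane. This lets estimates on two-point functions control all correlations. Together they give a lattice $c$-theorem, and from it conformal invariance. Neither rotation nor scale invariance is assumed.

We work in the full plane. We do not prove that the limit is independent of the subsequence, and we do not compute the exponents or the central charge. Bounded domains and interfaces are not treated.

**1.1.3. Related approaches.** Lattice stress tensors for solvable models appear in [KC] and, through deformations of the lattice, in [CGS]. Morinelli and Tanimoto [MT] derive Möbius covariance of Poincaré and dilation covariant nets under additional modular assumptions. Qiu [Q] obtains rotation invariance of two-point functions from axial and diagonal mirrors by continuation in the angle, and Lemma 2.2 uses the same kind of continuation. Section 4 follows the computation of [Z], in the form of Cardy's sum rule [Ca]. The dimension count in Section 5 is in the manner of [CM].

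### 1.2. Setup and main results

Spins take values in a finite set $\mathcal S$. A configuration on $\mathbb Z^2\subset\mathbb C$ has weight $\prod_{x\sim y}w(\sigma_x,\sigma_y)$, where $w$ is any symmetric, strictly positive function. Fix a spin value $*$. A set of sites is *pinned* if all its spins equal $*$. For finite $D$, let $\mu_D^*$ be the Gibbs measure with the complement of $D$ pinned. Our standing assumption is the following.

> **(M) Mixing.** For every $K$ there is $C_K$ such that
> $$C_K^{-1}\le\frac{\mu^*_D(\xi,\eta)}{\mu_D^*(\xi)\,\mu_D^*(\eta)}\le C_K$$
> for all finite $D$, all disjoint $\mathsf A,\mathsf B\subset D$ with $\operatorname{diam}\mathsf A\le K\operatorname{dist}(\mathsf A,\mathsf B)$, and all configurations $\xi$ on $\mathsf A$ and $\eta$ on $\mathsf B$.

Under (M) there is a unique Gibbs measure $\mu$, with expectation $\langle\cdot\rangle$. To allow for staggered order we translate only by vectors of $\mathbb L=2\mathbb Z^2$. We write $f(z)$ for the translate by $z\in\mathbb L$ of a function $f$ of the spins, and $[z]$ for a point of $\mathbb L$ nearest to $z\in\mathbb C$.

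Let $O$ be a real local observable with $\langle O\rangle=0$, invariant under the lattice symmetries fixing $0$. Put $g(r)=\langle O\cdot O([r])\rangle$. The next condition says that the model is critical and that $O$ has dimension less than two.

> **(R) Relevance.** There are $\kappa<2$ and $c_0,r_0>0$ such that $g(R)\ge c_0(r/R)^{2\kappa}g(r)>0$ for $R\ge r\ge r_0$.

For distinct points $z_1,\dots,z_n\in\mathbb C$ set
$$S^r_n(z_1,\dots,z_n)=g(r)^{-n/2}\,\langle O([rz_1])\cdots O([rz_n])\rangle .$$

**Theorem A (conformal covariance).** *Assume (M) and (R). Every sequence $r\to\infty$ has a subsequence along which all $S^r_n$ converge locally uniformly. Every such limit can be written as*
$$S_n(z_1,\dots,z_n)=\sum_{a_1,\dots,a_n=1}^N\langle\phi_{a_1}(z_1)\cdots\phi_{a_n}(z_n)\rangle ,$$
*with finitely many real fields $\phi_a$ of dimensions $0<\Delta_1<\dots<\Delta_N\le\kappa$. For every Möbius map $\varphi$ that is finite at the $z_l$,*
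$$\Big\langle\prod_l\phi_{a_l}(z_l)\Big\rangle=\prod_l|\varphi'(z_l)|^{\Delta_{a_l}}\,\Big\langle\prod_l\phi_{a_l}(\varphi(z_l))\Big\rangle .$$
*Moreover $S_2(0,z)=\sum_aC_a|z|^{-2\Delta_a}$ with all $C_a>0$. In particular, if $S_2(0,r)$ is a power of $r$, then $N=1$ and the $S_n$ themselves are Möbius covariant.*

Fields are defined in Section 5. Their correlations are limits of correlations of lattice observables, so they are reflection positive.

**Theorem B (Virasoro Ward identities).** *Under the same assumptions there is $c>0$, depending only on $w$, such that every limit in Theorem A carries a holomorphic field $T$ with the following property. Let each $\psi_l$ be either $T$, with $h_l=2$, or some $\phi_a$, with $h_l=\Delta_a/2$. Then*
$$\Big\langle T(z)\prod_l\psi_l(z_l)\Big\rangle=\sum_l\Big[\frac{h_l}{(z-z_l)^2}+\frac{\partial_{z_l}}{z-z_l}\Big]\Big\langle\prod_m\psi_m(z_m)\Big\rangle+\sum_{l:\,\psi_l=T}\frac{c/2}{(z-z_l)^4}\Big\langle\prod_{m\ne l}\psi_m(z_m)\Big\rangle .$$

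The Blume–Capel model has $\mathcal S=\{-1,0,1\}$ and $w(s,s')=\exp(\beta ss'+\zeta(s^2+s'^2)/4)$. No exact solution is known. By [GKP], the set of $\zeta$ for which the transition at $\beta_c(\zeta)$ is continuous is closed, contains $[-\log4,\infty)$, and is bounded below. Its boundary points are the tricritical points, where the model is expected to leave the Ising universality class.

**Theorem C (Blume–Capel model).** *Let $\beta=\beta_c(\zeta)$ be any point of continuous phase transition, for instance a tricritical point, and let $O=\sigma_0$. Then (M) and (R) hold, and $N=1$ in every limit. Thus every subsequential scaling limit of the spin correlations is Möbius covariant and satisfies the Virasoro Ward identities.*

### 1.3. Organization of the paper

Section 2 contains the a priori estimates. Section 3 constructs the lattice stress tensor, and Section 4 proves the $c$-theorem. Theorems A and B are proved in Section 5. Section 6 derives (M) from a crossing estimate for any monotone system and proves Theorem C. The Appendix proves the spectral lemma used in Section 2.

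## 2. Mixing and reflection positivity

### 2.1. Preliminaries

Let $Q_R=[-R,R]^2$ and let $\|f\|$ be the supremum norm. A function is *supported* in a set if it depends only on the spins there. Let $E_R$ be the conditional expectation given the spins at sites with $\|x\|_\infty\ge\lfloor R\rfloor$. We measure the influence of $f$ at distance $R$ in two ways:
$$N_R(f)=\|E_Rf\|,\qquad \omega_R(f)=\sup\{|\langle fF\rangle|:\ \|F\|\le1,\ F\text{ supported in }\operatorname{Re}z\ge R\}.$$
Both decrease in $R$. Constants $C$ may depend on the model.

Condition (M) is equivalent to a bound on the cross-ratios of $\mu_D^*(\xi,\eta)$. It survives conditioning on pinned sets and passing to infinite volume. It shows that the laws in $Q_r$ under any two boundary conditions on $\partial Q_{2r}$ are comparable. Doeblin's argument over dyadic annuli then gives uniqueness of $\mu$, and some $\alpha\in(0,1]$ such that
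$$\|E_Rf-\langle f\rangle\|\le C(r/R)^\alpha\langle|f|\rangle\qquad(f\text{ supported in }Q_r,\ R\ge2r).\tag{2.1}$$
If the $f_l$ are supported in $Q_R$ and the boxes $z_l+Q_R$ are disjoint, the Markov property gives
$$|\langle f_1(z_1)\cdots f_n(z_n)\rangle|\le N_R(f_1)\cdots N_R(f_n).\tag{2.2}$$

Let $\varrho$ be the rotation by $\pi/2$. Let $\vartheta$ be the reflection in the real axis followed by complex conjugation. Thus $\varrho(f(z))=(\varrho f)(iz)$ and $\vartheta(f(z))=(\vartheta f)(\bar z)$. We say that $f$ has *spin* $s\in\{0,\pm1,2\}$ if $\varrho f=i^sf$. The map $\vartheta$ preserves spin. Lattice derivatives are
$$\partial_1f=\tfrac14(f(2)-f(-2)),\quad \partial_2f=\tfrac14(f(2i)-f(-2i)),\quad \partial=\tfrac12(\partial_1-i\partial_2),\quad\bar\partial=\tfrac12(\partial_1+i\partial_2).$$

Every row, column or diagonal of sites separates the lattice, and reflection in it preserves $\mu$. By the Markov property, $\mu$ is reflection positive in all these lines. As usual [FILS], the normal translation $v$ is then a positive contraction of the associated Hilbert space. Here $v=2i$ for a row, $v=2$ for a column, and $v=\pm1+i$ for a diagonal. So if $F,G$ lie on opposite sides of the line and $v$ points towards $G$, then
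$$\langle F\,G(nv)\rangle=\int_{[0,\infty]}e^{-nE}d\nu(E),\qquad|\nu|\le\|F\|\|G\|,\quad n\ge0.\tag{2.3}$$
The measure $\nu$ is positive if $F$ is the conjugate mirror image of $G$. If $f$ has a spin and is supported in $Q_R$, $R\in\mathbb N$, the Cauchy–Schwarz inequality gives
$$\omega_R(f)^2\le\langle\vartheta f\cdot f(2iR)\rangle,\tag{2.4}$$
and the right side decreases in $R$.

### 2.2. The light cone and angular harmonics

**Lemma 2.1 (light cone).** *Let $r_j\to\infty$ and fix $K$. Let $F_j,G_j$ be bounded by $1$ and supported in the lower and upper half of $Q_{Kr_j}$, respectively. Along a subsequence, locally uniformly in $\operatorname{Im}z>0$,*
$$\langle F_j\,G_j([r_jz])\rangle\to\int_{[0,\infty)^2}e^{i(az-b\bar z)}\,d\nu(a,b),$$
*where $\nu$ has total variation at most $1$. In particular the limit is real analytic.*

The proof is in the Appendix.

**Lemma 2.2.** *Let $f_j,f_j'$ be bounded by $1$ and supported in $Q_{r_j}$. Let $G(z)$, $|z|>3$, be a subsequential limit of $\langle f_j\,f'_j([r_jz])\rangle$. Then $G(\rho e^{i\theta})=\sum_kG_k(\rho)e^{ik\theta}$ with $|G_k(\rho)|\le(6/\rho)^{|k|}$ for $\rho>6$.*

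*Proof.* For $\operatorname{Im}z>2$, Lemma 2.1 gives $G(z)=\int e^{i(a(z-2i)-b(\bar z+2i))}d\nu$. Substitute $z=\rho e^{i\theta}$, $\bar z=\rho e^{-i\theta}$, and let $\theta$ be complex. The integrand is bounded by $1$ when $\pi/6<\operatorname{Re}\theta<5\pi/6$ and $e^{|\operatorname{Im}\theta|}<\rho/6$. The four rotated sectors overlap and cover the circle. So $G(\rho e^{i\theta})$ is holomorphic and bounded by $1$ for $|\operatorname{Im}\theta|<\log(\rho/6)$, and we shift the contour defining $G_k$. ∎

### 2.3. One half-plane controls all correlations

**Proposition 2.3.** *For every $A$ there are an arbitrarily large $K$ and constants $C,R_0$ such that, for $R\ge R_0$ and $f$ supported in $Q_R$,*
$$N_{KR}(f)\le K^{-A}N_R(f)+C\,\omega_{2R}(f).\tag{2.5}$$

*Proof.* Replace $f$ by $E_Rf$, normalize $\|f\|=1$, and measure lengths in units of $R$. Let $\Xi$ be the supremum of $|\langle F_-fF_+\rangle|$ over $F_\pm$ bounded by $1$ and supported in $Q_K\cap\{\pm\operatorname{Im}z\ge2\}$.

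*Step 1. For all $K,\varepsilon$ there is $C$ such that $\Xi\le\varepsilon+C\omega_2(f)$ for large $R$.*

This is a Reeh–Schlieder argument. If the claim fails, there is a sequence with $R\to\infty$, $\omega_2(f)\to0$ and $|\langle F_-fF_+\rangle|\ge\varepsilon$. For real $x,x'\ge K+3$ we have $\langle F_-(x')fF_+(x)\rangle\to0$. By Lemma 2.1 all subsequential limits are analytic in $x$, so the same holds at $x=0$. Analyticity in $x'$ now gives $\langle F_-fF_+\rangle\to0$, a contradiction.

*Step 2. There are arbitrarily large $K$ such that $N_K(f)\le\frac12K^{-A}+C(K)\,\Xi$.*

For $l=\pm1,\dots,\pm k$, the $l$-th *gate* is the pair of segments $[lL-M,lL+M]\times\{\pm3\}$. Let $g_l$ be the indicator that it is pinned, divided by its probability. Take $L=C_0M$ with $C_0$ large. By (2.1), the conditional expectation of $g_l$ given the outside of $lL+Q_{L/3}$ lies in $[\frac34,\frac54]$. Put $K=(k+1)L$ and $P_\pm=\prod_{l=1}^k(1-g_{\pm l})$. By the Markov property,
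$$N_K\big(f-f(1-P_+)(1-P_-)\big)\le3\cdot4^{-k}.$$
The function $f(1-P_+)(1-P_-)$ is a signed sum of at most $4^k$ terms $f\prod_{l\in S}g_l$. Each $S$ contains a gate on either side of $f$.

Let $U$ be the smallest rectangle containing all gates. Let $\xi_\pm$ be configurations on its top and bottom sides in which the gates of $S$ are pinned. Given the boundary of $U$, the columns form a Markov chain. By (M), each square block of a pinned gate contracts total variation by a fixed factor. So the two vertical sides of $U$ change the conditional expectation of $f$ by at most $Ce^{-M/C}$.

Also $|\langle f\mid\xi_-,\xi_+\rangle|\le C(K)\Xi$. Indeed, (M) gives $\mu(\xi_-,\xi_+)\ge\mu(\xi_-)\mu(\xi_+)/C(K)$. Each $\mathbf 1_{\xi_\pm}/\mu(\xi_\pm)$ can be replaced by its conditional expectation given the outside of the $1$-neighbourhood of that side, and (M) bounds this by $C(K)$. Altogether,
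$$N_K(f)\le3\cdot4^{-k}+4^k(5/4)^{2k}\big(Ce^{-M/C}+C(K)\Xi\big).$$
Take $M$ to be a large multiple of $k$. Then $K=O(k^2)$, and Step 2 follows for large $k$. The two steps give (2.5). ∎

**Corollary 2.4.** *Let $f$ be supported in $Q_r$, let $R\ge2r\ge2$, and let $v\in\mathbb L$, $|v|\le r$. For every $A$,*
$$N_R(f)\le C_A\Big[(r/R)^AN_r(f)+\max_{r\le\rho\le R}(\rho/R)^A\omega_{2\rho}(f)\Big],\tag{2.6}$$
$$N_R(f(v)-f)\le C_A\Big[(r/R)^AN_r(f)+|v|\max_{r\le\rho\le R}(\rho/R)^A\rho^{-1}N_\rho(f)\Big].\tag{2.7}$$

*Proof.* Iterating (2.5) with exponent $A+1$ gives (2.6). For horizontal $v$, (2.3) gives $\omega_{4\rho}(f(v)-f)\le C|v|\rho^{-1}N_\rho(f)$, and we apply (2.6). Vertical $v$ are handled by rotation, and general $v$ by combining the two. ∎

### 2.4. Observables with spin

Fix a smooth $\chi\ge0$ supported in $[1,2]$ with $\int_{\mathbb C}\chi(|z|)\,d^2z=1$. For a function $G$ on $\mathbb L$ define the smoothed harmonics
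$$G_k[\rho]=4\rho^{-2}\sum_{z\in\mathbb L}\chi(|z|/\rho)\,e^{-ik\arg z}\,G(z).$$

**Lemma 2.5.** *Let $f$ have spin $s$, be bounded by $1$, and be supported in $Q_R$. For $K\ge10$ and $R\ge R_0(K)$ the following hold, with $C$ independent of $K$.*

*(i) If $s\ne0$, then $N_{KR}(f)\le CK^{-|s|}$.*

*(ii) Let $\vartheta f=f$ and $G(z)=\langle f\,f(z)\rangle$. Then*
$$\omega_{KR}(f)^2\le CK^{-8}+\begin{cases}2G_0[KR],&s=0,\\ 2G_4[KR]+2G_{-4}[KR],&s=2.\end{cases}$$

*Proof.* Writing $f=f_1+if_2$ with $\vartheta f_l=f_l$, we may assume $\vartheta f=f$ throughout. By compactness it suffices to consider a limit $G$ as in Lemma 2.2. By (2.4) we must bound $G(i\rho)$ for $K\le\rho\le2K$.

If $s=\pm1$, only harmonics $k\equiv2\pmod4$ occur, so $G(i\rho)\le C\rho^{-2}$. Otherwise only multiples of $4$ occur. Diagonal reflection positivity gives $G(\rho e^{i\pi/4})\ge0$ for $s=0$, and $G(\rho e^{i\pi/4})\le0$ for $s=2$. In these two cases respectively,
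$$G(i\rho)\le G(i\rho)+G(\rho e^{i\pi/4})=2G_0(\rho)+O(\rho^{-8}),$$
$$G(i\rho)\le G(i\rho)-G(\rho e^{i\pi/4})=2G_4(\rho)+2G_{-4}(\rho)+O(\rho^{-8})=O(\rho^{-4}).$$
Averaging over $\rho$ proves (ii). We also get $\omega_{KR}(f)\le CK^{-|s|}$, and (2.6) gives (i). ∎

## 3. Dislocations and the lattice stress tensor

**Definition 3.1.** Let $T$ and $\Theta$ be $\vartheta$-invariant functions of the spins, of mean zero and of spins $2$ and $0$. The pair is *conserved at scale $r\ge1$, with constant $M$,* if:

- both functions satisfy $\|\cdot\|\le M$ and $N_r(\cdot)\le Mr^{-2}$;
- for $R\ge r$, both are within $MR^{-10}$ of functions supported in $Q_R$;
- for $R\ge r$, $N_R(\bar\partial T+\partial\Theta)\le MR^{-10}$.

Put $B=1+2/\alpha$. A pair conserved at scale $1$ is a *stress tensor* if $T_{11}=-\frac1\pi\operatorname{Re}(T+\Theta)$ satisfies the flux identity
$$2\sum_{y\in2\mathbb Z,\ |y|\le r^B}\langle F_-\,T_{11}(iy)\,F_+\rangle=\langle F_-\,\partial_1F_+\rangle+o(1/r),\qquad r\to\infty.\tag{3.1}$$
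For every $K$, this must hold uniformly over $F_\pm$ bounded by $1$ and supported in $Q_{Kr}\cap\{\pm\operatorname{Re}z\ge r\}$.

**Theorem 3.2 (Noether theorem).** *Every model satisfying (M) has a stress tensor.*

### 3.1. Channels and slits

Normalize $w(*,*)=1$. Let $\mathbf t_n$ be the symmetric column-to-column transfer matrix between two pinned rows at distance $n$. Let $e^{\lambda(n)}$ be its Perron eigenvalue. A *slit* is a horizontal segment of sites, and $p(m)$ is the $\mu$-probability that the slit $[-m,m]$ is pinned.

Take $k$ rows inside the infinite strip between two pinned rows at distance $n$. They cut it into channels of heights $n_0,\dots,n_k\ge2$. Given integers $x_l\ge0$, let $P(m)$ be the probability in the strip that the $l$-th row is pinned on $[-m-x_l,m+x_l]$ for every $l$. Put
$$\Lambda=\sum_c\lambda(n_c)-\lambda(n),\qquad \mathbf s=\bigotimes_ce^{-\lambda(n_c)}\mathbf t_{n_c}.$$
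Then
$$\widetilde P(m):=e^{-2m\Lambda}P(m)=\|\mathbf s^mv\|_2^2 .\tag{3.2}$$
Here $v(\xi)>0$ is the normalized Perron vector of $\mathbf t_n$ at the column $\xi$, times the conditional probability, given $\xi$, that the $x_l$ sites to its left in the $l$-th row are pinned for every $l$.

**Lemma 3.3.** *We have $\widetilde P(m)\le C(k)\widetilde P(2m)$. Moreover, there are constants $\mathfrak f,\gamma$ such that*
$$\lambda(n)=\mathfrak fn+\gamma+O(1/n),\qquad p(m+1)/p(m)=e^{2\gamma}(1+O(1/m)).$$

*Proof.* Let $m'\ge m$. The ratio $P(m'+m)/P(m')$ is the conditional probability that all pinned slits extend by $2m$ sites to the left. The ratio $P(m'+2m)/P(m'+m)$ is the same probability given that they also extend by $2m$ sites to the right. Add the left extensions one at a time. By (M), the two ratios agree within a factor $C^k$.

Hence $u(m)=\log\widetilde P(m)-\log\widetilde P(2m)$ satisfies $u(2m)\ge2u(m)-Ck$. By (3.2) and the Perron–Frobenius theorem, $u(m)\to0$ as $m\to\infty$. This forces $u(m)\le Ck$ for all $m$.

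Now take $k=1$, $x_1=0$ and $n_0,n_1\ge8m$. By (2.1), $P$ and $p$ are comparable on $[m/2,4m]$. So $\log p(m')-2m'\Lambda$ has bounded oscillation there. This determines $\Lambda$ up to $O(1/m)$, independently of $n_0,n_1$. Therefore, for some $\gamma$,
$$\lambda(n_0)+\lambda(n_1)-\lambda(n_0+n_1)=\gamma+O(1/\min(n_0,n_1)).$$
By Fekete's lemma $\lambda(n)/n$ has a limit $\mathfrak f$, and repeated doubling gives the first expansion. The function $\log p(m')-2m'\gamma$ is convex, by (3.2) in the limit of wide strips. Its oscillation on $[m/2,4m]$ is bounded, which gives the second expansion. ∎

### 3.2. Dislocations with hidden cores

Fix $A=2B+20$ and integers $k\ge2A/\alpha$, $d\ge2A$. Constants may now depend on them. Let $R$ be a large power of $2$, and let $\ell=\ell_R$ be the multiple of $4$ nearest to $\sqrt R$.

The *comb* $\mathsf a_R$ consists of $k$ slits of half-length $\ell_R$. They are centred on the imaginary axis, at heights in $[R,3R/2]$ that are at least $R/(2k)$ apart. Two or three combs are *compatible* if:

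- each is a translate of $\mathsf a_R$ or $\mathsf a_{2R}$ by a vector of $\mathbb L$ with real part in $[-8,8]$;
- their ranges of heights are at least $R/4$ apart.

There is no upper bound on their vertical distances, and all estimates below are uniform in those distances. We write $f\approx f'$ if
$$|\langle F_-(f-f')F_+\rangle|\le CR^{-A}$$
for all local $F_\pm$ bounded by $1$ and supported in $\{\pm\operatorname{Re}z\ge R\}$.

For a slit $s$, let $h_s$ be the indicator that it is pinned, divided by its probability. Let $S$ be a set of slits from compatible combs, and put $h_S=\prod_{t\in S}h_t$. Take $s,s'\in S$ with $s$ below $s'$. The columns through the middle half of $s$ form a window, of width $2m$ say, which every slit crosses. Between consecutive slits of $S$ the window is a channel $c$, with height $n_c$ and end columns $\xi_c,\xi_c'$. For even $a\in[0,2d]$ define the local function
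$$X^a_{s,s'}(h_S)=h_S\prod_{c\text{ between }s\text{ and }s'}e^{-a(\mathfrak fn_c+\gamma)}\,\frac{\mathbf t_{n_c}^{2m+a}(\xi_c,\xi_c')}{\mathbf t_{n_c}^{2m}(\xi_c,\xi_c')}.$$
It inserts $a$ new columns between $s$ and $s'$, and so creates a dislocation inside each of these two slits. Its correlations with $F_\pm$ do not depend on the choice of window.

Extend $X^a_{s,s'}$ linearly to multilinear polynomials in the symbols $h_t$ that are divisible by $h_sh_{s'}$. Choose numbers $b_l$ with $\sum_{l=0}^db_lu(2l)=u'(0)$ for all polynomials $u$ of degree at most $d$. Set
$$\Phi_{s,s'}=\sum_{l=0}^db_lX^{2l}_{s,s'},\qquad\Phi_{s',s}=-\Phi_{s,s'} .$$

**Lemma 3.4.** *Let $q$ be a product of factors $h_t$ and $1-h_t$ over distinct slits, divisible by $h_sh_{s'}$.*

*(i) $\langle|X^a_{s,s'}(q)|\rangle\le C$ and $\langle X^a_{s,s'}(q)\rangle=\langle q\rangle+O(1/\ell)$.*

*(ii) If $q$ is divisible by $h_sh_{s'}h_{s''}$, then $\Phi_{s,s''}(q)\approx\Phi_{s,s'}(q)+\Phi_{s',s''}(q)$.*

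*(iii) If $q$ contains the factors $1-h_t$ for all slits $t$ of a comb, then $X^a_{s,s'}(q)\approx0$.*

*Proof.* For (i) and (ii) we may take $q=h_S$ and a common window. Work first in a very wide strip with pinned sides, and insert a separate number $a_c$ of columns in each channel between slits. In the notation of (3.2), the correlation with $F_\pm$ equals
$$\frac{e^{2m\Lambda}}{\prod_{t\in S}p(\ell_t)}\Big(\mathbf s^{m/2}v_-,\ \Big[\mathbf s^m\prod_c\big(e^{-2(\mathfrak fn_c+\gamma)}\mathbf t_{n_c}^2\big)^{a_c/2}\Big]\,\mathbf s^{m/2}v_+\Big),$$
where $\ell_t$ is the half-length of $t$. The vectors $v_\pm$ are bounded entrywise by the vectors $v$ that describe the parts of the slits to the right and to the left of the window. Let $P_\pm$ be the corresponding functions $P$. Since $\mathbf s$ has positive entries, Lemma 3.3 and (2.1) give
$$e^{2m\Lambda}\|\mathbf s^{m/2}v_\pm\|_2^2\le CP_\pm(m)\le C\prod_{t\in S}p(\ell_t).$$

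The operator in square brackets makes sense for real $a_c\in[0,2d]$. By Lemma 3.3, its eigenvalues are products of factors $y^{m/2}(e^{O(1/R)}y)^{a_c/2}$ with $y\in[0,1]$. So its derivatives of order $j$ in the $a_c$ have norm $O(\ell^{-j})$, and the same bound holds for the correlation.

Since $X^a_{s,s'}(h_S)\ge0$, this proves (i). Up to $O(\ell^{-d})$, each $\Phi$ is the sum of the partial derivatives at $0$ over the channels it stretches. This proves (ii). The bounds are uniform in the width of the strip, so they hold for $\mu$.

For (iii), consider the Gibbs measure on the graph stretched between $s$ and $s'$, with only these two slits pinned. The correlation equals $\langle X^a_{s,s'}(h_sh_{s'})\rangle$ times the expectation, in this measure, of $F_-F_+$ and the remaining factors of $q$. In these factors, $h_t$ is unchanged unless $t$ lies between $s$ and $s'$. In that case it becomes $e^{-a\gamma}/p(\ell_t)$ times the indicator that a slit of half-length $\ell_t+a/2$ is pinned.

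The boxes of radius $R/(10k)$ around the remaining slits are disjoint, and each is a box of the ordinary square lattice. By (2.1) and Lemma 3.3, the conditional expectation of each $h_t$ given the outside of its box is $1+O(R^{-\alpha/2})$. A whole comb of factors $1-h_t$ thus contributes $O(R^{-k\alpha/2})$. ∎

We now cancel the effect of the pinning. Order the slits of a comb $\mathsf a$ by height and put $q_s=h_s\prod_{t<s}(1-h_t)$. Then $\sum_{s\in\mathsf a}q_s=1-\prod_{t\in\mathsf a}(1-h_t)$. For compatible combs define
$$\Pi(\mathsf a,\mathsf b)=\sum_{s\in\mathsf a,\ s'\in\mathsf b}\Phi_{s,s'}(q_sq_{s'}).$$
This is antisymmetric and translation covariant. By Lemma 3.4(iii), the factor $\sum q_{s''}$ of a third compatible comb can be inserted up to $\approx$. Lemma 3.4(ii) then gives
$$\Pi(\mathsf a,\mathsf c)\approx\Pi(\mathsf a,\mathsf b)+\Pi(\mathsf b,\mathsf c).\tag{3.3}$$

### 3.3. Proof of Theorem 3.2

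*Step 1. A current at each scale.* With $e_1=1$, $e_2=i$ and $\mathsf b=\mathsf a_R+iR$, put
$$J^R_\nu=\tfrac14\big[\Pi(\mathsf b,\mathsf a_R+2e_\nu)-\Pi(\mathsf b,\mathsf a_R-2e_\nu)\big],\qquad W^R=\Pi(\mathsf a_R,\mathsf a_{2R}).$$
Apply (3.3) with a distant third comb. It shows that $\mathsf b$ can be replaced, up to $\approx$, by any other compatible comb. So $J_\nu^R(z)$ is, up to $\approx$, the lattice gradient of $z\mapsto\Pi(\mathsf b,\mathsf a_R+z)$ for a fixed distant $\mathsf b$. Also $W^R(z)\approx\Pi(\mathsf b,\mathsf a_{2R}+z)-\Pi(\mathsf b,\mathsf a_R+z)$. Hence
$$\partial_1J^R_2-\partial_2J^R_1\approx0,\qquad Y^R_\nu:=J_\nu^{2R}-J^R_\nu-\partial_\nu W^R\approx0 .$$
These functions are supported in $Q_{6R}$. They satisfy $N_{12R}\le C$, by Lemma 3.4(i) and (2.1). By (2.6) they satisfy $N_{R^2}\le CR^{-A}$.

*Step 2. Summation over scales.* Fix a large dyadic $R_0$ and define
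$$J_\nu=J_\nu^{R_0}+\sum_{R\ge R_0\text{ dyadic}}E_{R^2}Y_\nu^R .$$
The series converges uniformly, and $J_\nu$ is within $C\rho^{-A/2}$ of a function supported in $Q_\rho$. Put $W^{<R}=\sum_{R_0\le R'<R}W^{R'}$. Telescoping gives
$$J_\nu=J^R_\nu-\partial_\nu W^{<R}+Z^R_\nu,\qquad N_{R^2/4}(Z_\nu^R)\le CR^{-A}.\tag{3.4}$$
Consequently $N_\rho(\partial_1J_2-\partial_2J_1)\le C\rho^{-A/2}$. Put $T_{11}=J_2-\langle J_2\rangle$ and $T_{21}=\langle J_1\rangle-J_1$.

*Step 3. The flux.* Choose dyadic $R$ with $R^2\le r<4R^2$, and let $H$ be the largest even integer not exceeding $r^B$. The left side of (3.1) is the covariance of $F_-F_+$ with $2\sum_{|y|\le H}J_2(iy)$. Insert (3.4).

The terms $Z$ contribute $O(HR^{-A})=o(1/r)$. The terms $W$ telescope, and by (2.1) they contribute $O((r/H)^\alpha\log r)=o(1/r)$. By (3.3), the terms $J^R_2$ telescope too. With error $O(HR^{-A})$, they give the average of $\Pi(\mathsf a_R-iH',\mathsf a_R+iH')$ over $H'=H,H+2$.

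In each stretched graph that occurs here, $F_-$ and $F_+$ lie in an ordinary box of radius $H/2$, and they are $a$ columns further apart. Put $u(a)=\langle F_-F_+(a)\rangle$. By (2.1) and Lemma 3.4(i),
$$\langle F_-X^a_{s,s'}(q)F_+\rangle=\langle X^a_{s,s'}(q)\rangle\,u(a)+O(r^{-2}),\qquad\sum_{s,s'}\langle X^a_{s,s'}(q_sq_{s'})\rangle=1+o(1).$$
The covariance is therefore $\sum_lb_l(1+o(1))(u(2l)-u(0))+o(1/r)$. By (2.3), the first and second differences of $u$ are $O(r^{-1})$ and $O(r^{-2})$. Since $\sum_l2l\,b_l=1$, this proves (3.1).

*Step 4. Symmetry.* All these properties are preserved if we reflect $(T_{11},-T_{21})$ in either axis. By averaging, we may take $T_{11}$ even and $T_{21}$ odd under both reflections. Let $T_{22}$ and $T_{12}$ be their images under reflection in the diagonal. Then
$$T=-\tfrac\pi2\big(T_{11}-T_{22}-i(T_{12}+T_{21})\big),\qquad\Theta=-\tfrac\pi2\big(T_{11}+T_{22}+i(T_{21}-T_{12})\big)$$
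satisfy Definition 3.1. ∎

## 4. The lattice c-theorem

For a conserved pair put $G^T(z)=\langle T\,T(z)\rangle$, $G^\Theta(z)=\langle\Theta\,\Theta(z)\rangle$ and $\mathfrak c_R=R^4G^T_{-4}[R]$. All smoothed harmonics of $G^T$ and $G^\Theta$ are real, by $\vartheta$-invariance.

### 4.1. Decay of the trace

**Theorem 4.1.** *Let $(T,\Theta)$ be conserved at scale $r$ with constant $M$. Then*
$$\sup_{R\ge r}R^4N_R(T)^2+\int_r^\infty\rho^4N_\rho(\Theta)^2\,\frac{d\rho}\rho\le CM^2 .$$
*In particular $N_R(\Theta)=o(R^{-2})$. The limit $\mathfrak c=\lim\mathfrak c_R$ exists, and $\limsup R^4N_R(T)^2\le C\mathfrak c$. For $R\ge C_0r$,*
$$|\mathfrak c-\mathfrak c_R|\le C\int_{R/6}^\infty\rho^4N_\rho(\Theta)^2\,\frac{d\rho}\rho+CM^2R^{-1/2}.\tag{4.1}$$
*The constants $C,C_0$ depend only on the model.*

*Proof.* Take $M=1$. Put $t_R=R^2N_R(T)+R^{-1}$ and $\theta_R=R^2N_R(\Theta)+R^{-1}$. We apply the results of Section 2 to symmetric truncations of $T$ and $\Theta$; the terms $R^{-1}$ absorb the truncation errors. For example, (2.2) gives $|G^T(z)|\le C\rho^{-4}t_\rho^2$ and $|G^\Theta(z)|\le C\rho^{-4}\theta_\rho^2$ for $r\le\rho\le|z|/3$.

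For a function $u$ of $s=\log|z|^2$, write
$$[T]_\pm(u)=4\sum_{z\in\mathbb L}|z|^2e^{\pm4i\arg z}\,u\,G^T(z),\qquad[\Theta](u)=4\sum_{z\in\mathbb L}|z|^2\,u\,G^\Theta(z).$$
With $\chi_R=(R/|z|)^2\chi(|z|/R)$ we have $\mathfrak c_R=[T]_+(\chi_R)$.

*Step 1. Positivity.* Apply (2.5) with $A=3$ at scale $\rho/2$. Then bound $\omega_\rho$ by Lemma 2.5(ii) at scale $\rho/K_2$. After multiplication by $\rho^4$, the error in that lemma is $CK_2^{-4}\theta^2_{\rho/K_2}$, and likewise for $T$. Choosing $K_2$ large, we find constants $K_1,C_1,C_0$ such that for $\rho\ge C_0r$,
$$\begin{aligned}\theta^2_{K_1\rho}&\le C_1[\Theta](\chi_\rho)+\tfrac14\theta^2_{\rho/2}+\tfrac14\theta^2_{\rho/K_2}+C\rho^{-2},\\ t^2_{K_1\rho}&\le C_1\big([T]_+(\chi_\rho)+[T]_-(\chi_\rho)\big)+\tfrac14t^2_{\rho/2}+\tfrac14t^2_{\rho/K_2}+C\rho^{-2}.\end{aligned}\tag{4.2}$$

*Step 2. Conservation.* We have $\bar\partial^2G^T=-\langle\bar\partial T\cdot\bar\partial T(z)\rangle$ and $\partial^2G^\Theta=-\langle\partial\Theta\cdot\partial\Theta(z)\rangle$. So $\bar\partial^2G^T-\partial^2G^\Theta=O(|z|^{-10})$ for $|z|\ge C_0r$.

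Let $u$ vanish for $|z|\le R$, where $R\ge C_0r$. Suppose that $u$ and its first three $s$-derivatives are bounded by a decreasing function $\Psi(|z|)$, and that $\Psi(\rho)(t_\rho^2+\theta_\rho^2)\to0$. Sum by parts against $z^3\bar z\,u$ and against $z^{-1}\bar z^5u$. This gives
$$[T]_+\big(\partial_s(\partial_s+1)u\big)=[\Theta]\big((\partial_s+2)(\partial_s+3)u\big)+O(\mathcal E),\tag{4.3}$$
$$[T]_-\big((\partial_s+4)(\partial_s+5)u\big)=O\Big(\int_{R/6}^\infty\Psi(\rho)\theta_\rho^2\,\frac{d\rho}\rho+\mathcal E\Big).\tag{4.4}$$
Here $\mathcal E=\int_{R/6}^\infty\Psi(\rho)(t_\rho^2+\theta_\rho^2)\rho^{-2}d\rho$. It bounds the conservation error and the cost of replacing differences of the test function by derivatives.

*Step 3. Slow growth.* We claim that for every $\varepsilon\in(0,1)$,
$$t_R+\theta_R\le C_\varepsilon(R/r)^\varepsilon .\tag{4.5}$$
Lemma 2.5(i) gives $t_{KR}\le Ct_R$ for $R\ge\max(r,R_0(K))$, with $C$ independent of $K$. This proves the claim for $t$.

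Next solve $(\partial_s+2)(\partial_s+3)u=\chi_R$ with $u=0$ for $|z|\le R$. We may take $\Psi(\rho)=C\min(1,(R/\rho)^4)$, which is allowed since $N_\rho(\Theta)\to0$ by (2.1). Monotonicity of $N_\rho$ and (4.3) give
$$[\Theta](\chi_R)\le C_\varepsilon(R/r)^{2\varepsilon}+CR^{-1}\theta^2_{R/6}.$$
Increase $C_0$ so that $C_1CR^{-1}\le\frac14$. Induction in (4.2) now proves the claim for $\theta$. In particular, $\mathcal E=O(R^{-1/2})$ whenever $\Psi\le C$.

*Step 4. The sum rule.* For small $\tau>0$ put
$$u=\int_{C_0r}^\infty\chi_\rho\,(r/\rho)^{2\tau}\frac{d\rho}\rho,\qquad U=\int_r^\infty\theta_\rho^2\,(r/\rho)^{2\tau}\frac{d\rho}\rho .$$
By (4.5), $U$ and its analogue for $t$ are finite. Integrating (4.2) gives, uniformly in $\tau$,
$$U\le2C_1[\Theta](u)+C,\qquad[T]_+(u)+[T]_-(u)\ge-C.$$
For $|z|\ge2C_0r$ we have $\partial_su=-\tau u$, and the region $|z|\le2C_0r$ contributes $O(1)$ to each sum. So (4.4) gives $|[T]_-(u)|\le CU+C$. Then (4.3) gives
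$$(2-\tau)(3-\tau)[\Theta](u)=-\tau(1-\tau)[T]_+(u)+O(1)\le C\tau U+C .$$
Hence $U\le C$ for all small $\tau$. Letting $\tau\to0$ proves the bound on $\Theta$.

*Step 5. Convergence.* For $R'>R$, solve $\partial_s(\partial_s+1)u=\chi_R-\chi_{R'}$ with $u=0$ for $|z|\le R$. The right side has integral zero in $s$, so we may take $\Psi(\rho)=C\min(1,(R'/\rho)^2)$. By (4.3), $|\mathfrak c_R-\mathfrak c_{R'}|$ is bounded by the right side of (4.1). Thus $\mathfrak c_R$ converges, and it is bounded because $\mathfrak c_{C_0r}=O(1)$.

Solving $(\partial_s+4)(\partial_s+5)u=\chi_R$ and using (4.4), we see that $|[T]_-(\chi_R)|$ is also bounded by the right side of (4.1). The second line of (4.2) now gives $\sup t_R\le C$ and $\limsup t_R^2\le2C_1\mathfrak c$. ∎

### 4.2. Choosing the stress tensor

Let $V$ be local, $\vartheta$-invariant and of spin $1$. If $(T,\Theta)$ is a stress tensor, so is $(T+\partial V,\Theta-\bar\partial V)$. Indeed, $T_{11}$ changes by a vertical derivative, which contributes $o(1/r)$ to (3.1) by (2.1).

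Special conformal invariance requires the right choice among these tensors. Let $\mathfrak c_*\ge0$ be the infimum of $\mathfrak c$ over all stress tensors.

**Corollary 4.2.** *Let $(T,\Theta)$ be a stress tensor with $\mathfrak c\le\mathfrak c_*+\eta$, where $0<\eta\le1$. Let $V$ be as above and supported in $Q_{r/2}$, with $\|\partial_1V\|,\|\partial_2V\|\le r^{-2}$. Put $G(z)=\langle\partial V\cdot T(z)\rangle$ and $R=C_0r$. Then, uniformly in $V$,*
$$|R^4G_{-4}[R]|\le C\sqrt\eta+o(1)\qquad(r\to\infty),$$
*where $C$ does not depend on the tensor.*

*Proof.* The pair $(\partial V,-\bar\partial V)$ is conserved at scale $r$ with constant $1$. For $x\in[-1,1]$, the tensor $(T+x\partial V,\Theta-x\bar\partial V)$ is conserved at scale $r$ with a constant independent of $r$ and $V$, by Theorem 4.1. Apply (4.1) to it, and bound the terms quadratic in $V$ by Theorem 4.1. This gives
$$\mathfrak c_*\le\mathfrak c+2xR^4G_{-4}[R]+Cx^2+o(1).$$
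Take $x=\pm\sqrt\eta$. ∎

## 5. Ward identities in the scaling limit

### 5.1. Fields

By (2.4), (2.6) and (R) we have $N_R(O)\le Cg(R)^{1/2}$ for large $R$. Then (2.7) gives $N_R(O(v)-O)\le CR^{-1}g(R)^{1/2}$ for $v=2,2i$. By (2.2), the functions $S_n^r$ are locally bounded and asymptotically equicontinuous. This proves the first assertion of Theorem A.

Fix $r_j\to\infty$ along which they converge, and a free ultrafilter on the indices $j$. Limits in $j$ are taken along it. Let $\mathfrak B$ be the Banach algebra of bounded sequences $f=(f_j)$ of functions of the spins, modulo those with $\lim\|f_j\|=0$. Lengths are now measured in units of $r_j$:
$$\langle f\rangle=\lim\langle f_j\rangle,\qquad f(z)=\big(f_j([r_jz])\big),\qquad E_\varepsilon f=(E_{\varepsilon r_j}f_j).$$
The estimates of Section 2 pass to $\mathfrak B$, where they hold at all scales.

A *field of order $d$* is a family $\phi=(\phi^\varepsilon)_{\varepsilon>0}$ in $\mathfrak B$ such that:

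- $\phi^\varepsilon$ is supported in $Q_\varepsilon$;
- $E_\varepsilon\phi^{\varepsilon'}=\phi^\varepsilon$ for $\varepsilon'<\varepsilon$;
- $\|\phi^\varepsilon\|=O(\varepsilon^{-d})$ as $\varepsilon\to0$.

Correlations of fields at distinct points are defined using any sufficiently small $\varepsilon$. They are locally Lipschitz by (2.7). The family $\phi_O^\varepsilon=(g(r_j)^{-1/2}E_{\varepsilon r_j}O)$ is a field of order $\kappa$, and its correlations are the $S_n$.

Let $\phi$ be a field with a spin. By (2.4), and (2.6) with its inner radius sent to zero,
$$\|\phi^\varepsilon\|^2\le C_A\sup_{\rho\le\varepsilon}\,(\rho/\varepsilon)^{2A}\,\langle\vartheta\phi(0)\,\phi(4i\rho)\rangle\qquad(A>d).\tag{5.1}$$
By (2.3), the two-point function here is the Laplace transform of a positive measure. If it vanishes at one point, it vanishes for all $\rho$, and so $\phi=0$.

### 5.2. The holomorphic stress tensor

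For each $m$ choose a stress tensor $(T^m,\Theta^m)$ with $\mathfrak c\le\mathfrak c_*+1/m$. Use Theorem 4.1, and apply (2.7) to a truncation of $T^m$ at radius $\sqrt R$. For all sufficiently large $R$ we get
$$N_R(T^m)\le CR^{-2},\quad N_R(T^m(v)-T^m)\le CR^{-3},\quad N_R(\Theta^m)\le\frac{R^{-2}}m,\quad|\mathfrak c_R-\mathfrak c_*|\le\frac2m .$$
Here $v=2,2i$, and $C$ is independent of $m$.

Let $m=m(j)\to\infty$ slowly enough that these bounds hold for all $R\ge\sqrt{r_j}$, and that the error terms in Definition 3.1 and Corollary 4.2 remain negligible on those scales. Then $T^\varepsilon=(r_j^2E_{\varepsilon r_j}T^{m(j)})$ is a $\vartheta$-invariant field of spin $2$ and mean zero. It satisfies $\|T^\varepsilon\|\le C\varepsilon^{-2}$ for all $\varepsilon>0$.

Let $F\in\mathfrak B$ have compact support. The function $z\mapsto\langle T(z)F\rangle$ is locally Lipschitz off that support. It is holomorphic there: sum the conservation law against a test function and use $r_j^2N_{\varepsilon r_j}(\Theta^{m(j)})\to0$.

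The same argument works under any sequence of boundary conditions on $Q_\varepsilon$. So for a field $\phi$ of order $d$, the $\mathfrak B$-valued function $E_\varepsilon[T(z)\phi]$ is holomorphic in $0<|z|<\varepsilon/2$, with norm $O(|z|^{-2-d})$. Define fields $L_k\phi$ by its Laurent expansion,
$$E_\varepsilon[T(z)\phi]=\sum_{k\in\mathbb Z}z^{-k-2}(L_k\phi)^\varepsilon .$$
By Cauchy's estimates, $L_k\phi$ has order $d-k$ and vanishes for $k>d$. The operators $L_k$ commute with $\vartheta$ and lower the spin by $k$ modulo $4$.

**Proposition 5.1.** *For any fields $\phi_1,\dots,\phi_n$, put $S=\langle\prod_l\phi_l(z_l)\rangle$. The meromorphic function $t(z)=\langle T(z)\prod_l\phi_l(z_l)\rangle$ is $O(z^{-4})$ at infinity, and its residue at $z_l$ is $\partial_{z_l}S$.*

*Proof.* For compactly supported $F$, (2.1) and (2.2) give $\langle T(z)F\rangle=O(|z|^{-2-\alpha})$. So $\mathfrak m(F)=\lim_{z\to\infty}z^3\langle T(z)F\rangle$ exists. We must show that it vanishes.

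The functional $\mathfrak m$ is translation invariant, $\mathfrak m(\varrho F)=i\,\mathfrak m(F)$, and $\mathfrak m(\vartheta F)=\overline{\mathfrak m(F)}$. We may therefore take $F$ of spin $1$ and $\vartheta$-invariant. We may also replace each $F_j$ by its average over translations against a smooth radial bump of width $r_j$. Corollary 4.2 then applies to a constant multiple of $F_j/r_j$. It shows that the coefficient of $z^{-4}$ in $-\partial_z\langle T(z)F\rangle$ is zero. That coefficient is $3\mathfrak m(F)$.

For the residues, we may take the fields real. Suppose first that the $z_l$ have distinct real parts and distinct imaginary parts. In the limit, $T_{11}$ becomes $-\frac1\pi\operatorname{Re}T$. By dominated convergence and (2.3), the flux identity on a vertical line avoiding the $z_l$ becomes
$$\sum_{z_l\text{ on the right}}\partial_{x_l}S=-\frac1\pi\operatorname{Re}\int t\,dy=2\sum_{z_l\text{ on the right}}\operatorname{Re}\operatorname{Res}_{z_l}t .$$
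Since $\varrho T=-T$, on a horizontal line it becomes
$$\sum_{z_l\text{ above}}\partial_{y_l}S=\frac1\pi\operatorname{Re}\int t\,dx=-2\sum_{z_l\text{ above}}\operatorname{Im}\operatorname{Res}_{z_l}t .$$
Moving the lines gives $\operatorname{Res}_{z_l}t=\partial_{z_l}S$. The residues are continuous in the points and $S$ is locally Lipschitz. So $S$ is $C^1$ and the identity holds everywhere. ∎

### 5.3. Proof of Theorem A

Let $\mathfrak F$ be the space of fields of order $\kappa$, spin $0$ and mean zero. It contains $\phi_O$.

*Step 1. $\mathfrak F$ is finite-dimensional.* Take $n$ independent fields in $\mathfrak F$, and let $\Gamma(\varepsilon)$ be the Gram determinant of their components $\phi^\varepsilon$ in $L^2(\mu)$. By (2.1), a combination of zero $L^2$ norm at scale $\varepsilon$ vanishes at scale $2\varepsilon$. So $\Gamma(\varepsilon)>0$ for small $\varepsilon$.

On functions supported in $Q_\varepsilon$, the operator $E_{2\varepsilon}$ has a bounded kernel by (M), and hence a bounded Hilbert–Schmidt norm. The arithmetic–geometric mean inequality gives $\Gamma(2\varepsilon)\le(C/n)^n\Gamma(\varepsilon)$. But $\Gamma(\varepsilon)=O(\varepsilon^{-2\kappa n})$, so $n\le4^\kappa C$.

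*Step 2. Ward identities.* Let $\phi\in\mathfrak F$. Since $\kappa<2$, we have $L_k\phi=0$ for $k\ge2$. The field $L_1\phi$ has spin $-1$ and order $\kappa-1$. By Lemma 2.5(i), $\|(L_1\phi)^\rho\|\le C(\varepsilon/\rho)\,\varepsilon^{1-\kappa}$, which tends to $0$ with $\varepsilon$. So $L_1\phi=0$.

Let $v$ be a polynomial of degree at most $2$. By Proposition 5.1 the residues of $v\,t$ sum to zero. For fields in $\mathfrak F$ this reads
$$\sum_l\Big[v(z_l)\,\partial_{z_l}\langle\phi_1(z_1)\cdots\phi_n(z_n)\rangle+v'(z_l)\,\langle\phi_1(z_1)\cdots(L_0\phi_l)(z_l)\cdots\phi_n(z_n)\rangle\Big]=0.\tag{5.2}$$
The case $n=1$ gives $\langle L_0\phi\rangle=0$. Thus $L_0$ maps $\mathfrak F$ into itself.

*Step 3. Diagonalization.* Let $\phi,\phi'\in\mathfrak F$ and $G(z)=\langle\phi(0)\phi'(z)\rangle$. Only harmonics with $4\mid k$ occur in $G$. By Lemma 2.2 they are $O(\varepsilon^{|k|-2\kappa})$ for every small $\varepsilon$. So $G$ depends only on $\rho=|z|$. Now (5.2) with $v=z$ and $v=z^2$ gives
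$$\langle(L_0\phi)(0)\,\phi'(z)\rangle=\langle\phi(0)\,(L_0\phi')(z)\rangle=-\tfrac14\rho\,\partial_\rho G .\tag{5.3}$$

By (5.1), the Hermitian form $\langle\vartheta\phi(0)\,\phi'(i)\rangle$ is positive definite on $\mathfrak F$. By (5.3), $L_0$ is self-adjoint for it. Also by (5.3), $L_0$ is determined by the two-point functions, so it commutes with complex conjugation.

Hence $\phi_O=\sum_{a=1}^N\phi_a$, where the $\phi_a$ are nonzero, real and $\vartheta$-invariant, and $L_0\phi_a=\frac12\Delta_a\phi_a$ with distinct real $\Delta_a$. By (5.3),
$$\langle\phi_a(0)\phi_b(z)\rangle=\delta_{ab}\,C_a|z|^{-2\Delta_a},\qquad C_a>0.$$
Mixing gives $\Delta_a>0$, and the order bound gives $\Delta_a\le\kappa$.

For these fields, the real part of (5.2) is the infinitesimal form of Möbius covariance along the flow of $v$. A Möbius map that is finite at the $z_l$ can be joined to the identity through such maps, because the others form a set of real codimension two. Integrating along this path completes the proof. ∎

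### 5.4. Proof of Theorem B

By Proposition 5.1 it suffices to find the principal parts in $z$. At the fields $\phi_a$ they were found above.

The function $\langle T(z)T(0)\rangle$ is holomorphic and bounded by $C|z|^{-4}$ on $\mathbb C\setminus\{0\}$. So it equals $c/(2z^4)$, where $\frac c2\int\chi(|z|)|z|^{-4}d^2z=\mathfrak c_*$. Thus $c$ does not depend on the subsequence or on $O$. If $c$ were zero, (5.1) would give $T=0$, contradicting $\Delta_a>0$.

We have $L_kT=0$ for $k>2$. The field $L_2T$ has order $0$, so by (2.1) it equals its mean $c/2$. Let $F$ be a product of fields at other points, and put $t_k(z')=\langle(L_kT)(z')F\rangle$. The function $\langle T(z)T(z')F\rangle$ is symmetric in $z,z'$. Comparing its two Laurent expansions gives $t_1=0$ and $t_0'=2t_{-1}$.

By Proposition 5.1, $t_{-1}=\partial_{z'}\langle T(z')F\rangle$. Both $t_0$ and $\langle T(z')F\rangle$ vanish at infinity, because $\langle L_0T\rangle=\langle T\rangle=0$. So $t_0=2\langle T(z')F\rangle$, as required. ∎

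## 6. Monotone systems and the Blume–Capel model

Let $\mathcal S$ be totally ordered, with largest element $+$ and smallest element $-$. The model is *monotone* if $\log w$ is supermodular. Its Gibbs measures, and all their marginals, then satisfy the FKG lattice condition [KR].

**Proposition 6.1.** *Consider a monotone model with boundary condition $-$ on $\partial Q_{4n}$. Suppose that, with probability bounded below uniformly in $n$, every path from $Q_n$ to $\partial Q_{2n}$ meets a $+$ spin. Then (M) holds with $*=+$.*

*Proof.* Write $P=\mu_D^+$. By the lattice condition, the cross-ratio
$$\frac{P(\xi,\eta)\,P(-_{\mathsf A},-_{\mathsf B})}{P(\xi,-_{\mathsf B})\,P(-_{\mathsf A},\eta)}$$
increases in $\xi$ and in $\eta$, and it is at least $1$. So it suffices to bound it at $(+_{\mathsf A},+_{\mathsf B})$.

Given $-_{\mathsf B}$, explore the non-$+$ clusters of $\mathsf B$ together with their $+$ boundary. Let $\mathcal C$ be the event that the explored set avoids $\mathsf A$. On $\mathcal C$, the conditional odds of $+_{\mathsf A}$ against $-_{\mathsf A}$ are the same as if the whole explored set were $+$. By monotonicity they are at least the odds given $+_{\mathsf B}$. Summing over explorations,
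$$P(+_{\mathsf A}\mid-_{\mathsf B})\ge P(-_{\mathsf A},\mathcal C\mid-_{\mathsf B})\,\frac{P(+_{\mathsf A}\mid+_{\mathsf B})}{P(-_{\mathsf A}\mid+_{\mathsf B})}.$$
So the cross-ratio is at most $1/P(\mathcal C\mid-_{\mathsf A},-_{\mathsf B})$.

Let $\delta$ be the $\ell^\infty$ distance between $\mathsf A$ and $\mathsf B$. If $\delta$ is bounded, so is the size of $\mathsf A$, and (M) follows from $w>0$. Otherwise, cover the sites at distance $\lfloor\delta/2\rfloor$ from $\mathsf A$ by $C(K)$ boxes of radius $n=\lfloor\delta/20\rfloor$. If the event in the hypothesis occurs around every box, then $\mathcal C$ occurs. By monotonicity and the FKG inequality, this has probability bounded below in terms of $K$. ∎

*Proof of Theorem C.* The Blume–Capel model is monotone. We use its dilute random-cluster representation $\mathbb P$ [GG, GKP], in which closed vertices get spin $0$ and clusters get independent uniform signs. This measure has the FKG and domain Markov properties and is monotone in the boundary condition.

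The input we need comes from the quadrichotomy theorem of [GKP]. At a continuous transition, crossing probabilities of rectangles of fixed aspect ratio are bounded away from $0$ and $1$. The bounds are uniform in the size, and in boundary conditions imposed at a distance comparable to the size.

Under wired conditions on $Q_{4n}$ there is thus, with probability bounded below, an open circuit in $Q_{2n}\setminus Q_n$ surrounded by a dual circuit. Its cluster gets the sign $+$ with probability $\frac12$. Proposition 6.1 gives (M).

Let $\pi(r,R)=\mathbb P(Q_r\leftrightarrow\partial Q_R)$. The usual gluing of crossings and circuits gives, for $R\ge4r$,
$$g(R)\asymp\pi(1,R)^2,\qquad\pi(1,R)\asymp\pi(1,r)\,\pi(r,R),\qquad\mathbb P(Q_r\leftrightarrow[R]+Q_r)\le C\pi(r,R)^2 .$$
A crossing of a square of side $4R$ meets one of $O(R/r)$ boxes of radius $r$ on its middle line. So $\pi(r,R)\ge r/(CR)$, and (R) holds with $\kappa=1$.

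It remains to show that $N=1$. The spin flip preserves two-point functions, so it commutes with $L_0$ by (5.3). Hence every $\phi_a$ is odd. Let $f,f'$ be odd and supported in $Q_r$. If $Q_r$ is not connected to $[R]+Q_r$, flipping all clusters that meet $Q_r$ changes the sign of $f\,f'([R])$. Therefore
$$|\langle f\,f'([R])\rangle|\le C\|f\|\|f'\|\,g(R)/g(r).$$
Apply this to $\phi_a^\varepsilon$, whose norm is $O(\varepsilon^{-\Delta_a})$ by (5.1). We obtain
$$C_a\le C\varepsilon^{-2\Delta_a}/S_2(0,\varepsilon)=O(\varepsilon^{2(\Delta_N-\Delta_a)}).$$
Letting $\varepsilon\to0$ shows that $\Delta_a=\Delta_N$ for every $a$. ∎

## A. Appendix: the light cone

We use two classical results.

**Flat tube theorem** (Malgrange–Zerner; see [JP], and [OS] for its use in Euclidean field theory). Let $U$ be continuous on $(0,\infty)^2$. Suppose that in each variable, the other being fixed, it extends holomorphically to the right half-plane with $|U|\le1$. Then $U$ extends holomorphically to $\{|\arg u|+|\arg v|<\pi/2\}$, with $|U|\le1$.

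**Lévy–Raikov theorem** [Lu]. Suppose that the Fourier transform of a finite positive measure on $\mathbb R$ extends holomorphically to a neighbourhood of the segment $i(-t,t)$. Then the Fourier integral converges on that segment and equals the extension.

*Proof of Lemma 2.1.* In the Hilbert space of the real axis, vertical translation by $2$ is a positive contraction. It commutes with horizontal translation, which is unitary. So for $x+iy\in r_j^{-1}\mathbb L$ with $y\ge0$,
$$U_j(x+iy):=\langle F_j\,G_j(r_j(x+iy))\rangle=\int e^{-yE+ixp}\,d\nu_j(E,p),$$
where $E\ge0$, $|p|\le\pi r_j/2$ and $|\nu_j|\le1$. By the Cauchy–Schwarz inequality for spectral measures, it suffices to treat $F_j=\vartheta G_j$. Then $\nu_j\ge0$.

Write $z=iy_0+u(1+i)+v(-1+i)$ with $y_0=3K$. For $u,v\ge0$, the two supports are separated by a diagonal of each direction. By (2.3), $U_j$ is a Laplace transform in $u$, and also in $v$, of a measure of variation at most $1$. In particular the $U_j$ are equicontinuous for $u,v\ge1$.

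By Lévy's inequality, the measures $e^{-(y_0+4)E}\nu_j$ are therefore tight in $p$. Pass to a vague limit $\nu$ of the $\nu_j$ on $[0,\infty)\times\mathbb R$. Then $U_j\to U=\int e^{-yE+ixp}d\nu$ locally uniformly in $y>0$.

By normal families, $U$ satisfies the hypotheses of the flat tube theorem in $(u,v)$. Take $u=(t+x)/2$ and $v=(t-x)/2$ with $x$ purely imaginary. The condition $|\arg u|+|\arg v|<\pi/2$ becomes $|x|<t$. The Lévy–Raikov theorem gives
$$\int e^{-(y_0+t)E+\eta p}\,d\nu\le1\qquad\text{for }|\eta|<t .$$
Letting $t\to\infty$ shows that $\nu$ is supported in $\{|p|\le E\}$. Put $a=(E+p)/2$ and $b=(E-p)/2$. ∎
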